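\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\frac{1}{2}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\bv}{\mathbf{b}}
\newcommand{\ef}{\mathfrak{e}}
\newcommand{\OU}{\mathsf{T}}
\newcommand{\op}{\mathrm{op}}
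\newcommand{\inj}{\mathrm{inj}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}

\title[Lower large deviations for spin glasses]{Lower large deviations for integrated exponentials of Gaussian polynomials -- application to spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study deviations below the Parisi value for the free energy and the ground state energy of mixed $p$-spin glasses without external field, on the cube and on the sphere. An interaction of degree $p\geq3$ gives large deviations at speed~$N^p$, with an explicit rate function, at every temperature. An interaction of degree two gives the speed~$N^2$ predicted by Parisi and Rizzo for the Sherrington-Kirkpatrick model. We deduce the asymptotic volume radius of the unit ball of the injective norm on symmetric tensors.
\end{abstract}

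\maketitle
\tableofcontents

\section{Introduction}

Mean-field spin glasses are random polynomials in a large number~$N$ of variables. In the $p$-spin model~\cite{Derrida}, the energy of a configuration $s\in\{\pm1\}^N$ is
\begin{equation}\label{eq:pspin}
H_N(s):=\sqrt{N}\binom{N}{p}^{-\half}\sum_{i_1<\dots<i_p}g_{i_1\dots i_p}s_{i_1}\cdots s_{i_p},
\end{equation}
with independent standard Gaussian couplings. The case $p=2$ is the Sherrington-Kirkpatrick (SK) model~\cite{SK}. The free energy at inverse temperature~$\beta$ and the ground state energy,
$$
\frac{1}{\beta N}\log\left(2^{-N}\sum_{s}\E^{\beta H_N(s)}\right)
\qquad\text{and}\qquad
\frac1N\max_sH_N(s),
$$
converge to constants given by the Parisi formula. To exceed these constants it is enough to raise the energy of one configuration, and the probability is exponentially small in~$N$. To fall below them, all the good configurations have to be spoilt at once. We address the problem of finding the speed and the rate of this second kind of deviation. For example, if~$\ef_p$ denotes the limiting ground state energy of~\eqref{eq:pspin}, we show that
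\begin{equation}\label{eq:intro}
\lim_{N\uparrow\infty}\binom{N}{p}^{-1}\log\PP\left(\max_sH_N(s)\leq u\,\ef_pN\right)=\log(u)+\frac{1-u^2}{2},
\end{equation}
for all $p\geq3$ and $u\in(0,1)$. Thus the cheapest way to lower the ground state is to multiply all the couplings by~$u$.

Our starting point is the treatment of left tails by Jacquier, Oumgari, Pirjol and Zhu~\cite{JOPZ}, for integrated exponentials of Gaussian Volterra processes. They use the convexity of $f\mapsto\log\int\E^f$ to view the left tail as a convex problem over Cameron-Martin shifts. An explicit shift bounds its value on one side, and Jensen's inequality, which replaces the constraint by a linear one, bounds it on the other. The free energy is the same functional of another Gaussian process, and we keep this scheme with two changes. Shifts are replaced by transport maps, and Jensen's inequality is applied under the Gibbs measure of an auxiliary spin glass rather than under the uniform measure. The main work is to show that the resulting linear constraint only sees the linear part of the transport map. The two bounds then agree.

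We first review the earlier work on which we build.

\subsubsection*{Upper deviations}
Talagrand~\cite{Tal07} computed the growth rate of the positive moments of the partition function, which govern deviations at speed~$N$. Replica computations can be found in~\cite{PR08,LFL}. Rigorous results for the ground state are due to Huang and Sellke~\cite{HS} on the sphere, and to Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat~\cite{CGKLM} on the cube.

\subsubsection*{Lower deviations}
Dotsenko, Franz and M\'ezard~\cite{DFM} predicted that, without external field, negative moments of fixed order only reproduce the typical free energy; see~\cite{Tal07}, and~\cite{ChenConvex} for a quantitative proof. This says that the speed exceeds~$N$, as also seen numerically in~\cite{ABM}. For the SK model, Parisi and Rizzo~\cite{PR10} predicted the speed~$N^2$. For the spherical $2$-spin model, whose ground state is an extreme eigenvalue, both speed and rate follow from random matrix theory~\cite{BG,DM}. The closest result to ours is again in~\cite{HS}, where the lower tail of the ground state of spherical models without external field is bounded by~$\E^{-cN^2}$. We do not know of an earlier proof of this bound on the cube, nor of an earlier determination of the speed or the rate for $p\geq3$, on either space.

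\subsubsection*{Disorder chaos}
Samples from the Gibbs measures of two correlated Hamiltonians are nearly orthogonal. This was proved by Chatterjee~\cite{Chatterjee}, with further results in~\cite{ChenChaos,CHL,Eldan}. Lemma~\ref{lem:chaos} below follows Chatterjee's method, applied to moments of order proportional to~$N$, and its first step is an argument of Lata\l a~\cite[Section~1.4]{TalBook}.

\subsubsection*{Convexity and transport}
Left tails of integrated exponentials have also been studied for multiplicative chaos~\cite{BOW} and, through the Gaussian convexity of~\cite{ChenConvex}, for directed polymers~\cite{LX}. Our use of convexity goes through Caffarelli's contraction theorem~\cite{Caffarelli}. Reading entropy bounds off the Monge-Amp\`ere equation is a method of Cordero-Erausquin~\cite{CE}.

\medskip
The new results are the following.
\begin{itemize}
\item Theorem~\ref{thm:LDP}(i) gives the exact lower tail rate at speed~$N^p$ for $p\geq3$, at positive and zero temperature. In a mixed model the interactions are switched off one after the other, and the speed increases with the depth of the deviation.
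\item Theorem~\ref{thm:LDP}(ii) shows that the speed is exactly~$N^2$ for interactions of degree two, and in particular for the SK model. In this case we do not obtain the rate.
\item Section~\ref{sec:applications} treats negative moments, models with repeated indices, and the injective norm of symmetric tensors.
\end{itemize}

Section~\ref{sec:setup} contains the model and the main theorem, and Section~\ref{sec:applications} its consequences. Appendix~\ref{sec:conventions} relates the two usual definitions of the Hamiltonian, and the main theorem is proved in Appendix~\ref{sec:proofs}.

\section{Setup and main results}\label{sec:setup}

\subsection{Setup}
Let~$\Sigma_N$ be either the cube $\{\pm N^{-1/2}\}^N$ or the unit sphere of~$\RR^N$, with uniform probability measure~$\lambda$. Fix an integer $D\geq2$; throughout, $N$ is large in terms of~$D$. For $0\leq p\leq D$, the \emph{harmonics of degree~$p$} are the linear combinations of $\sigma_{i_1}\cdots\sigma_{i_p}$, $i_1<\dots<i_p$, on the cube, and the spherical harmonics of degree~$p$ on the sphere. They form a subspace of~$L^2(\lambda)$ of dimension $n_p\sim N^p/p!$. Given an orthonormal basis $(Y_{p,i})_{i\leq n_p}$ of it,
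$$
\theta_p(\sigma):=n_p^{-\half}\left(Y_{p,i}(\sigma)\right)_{i\leq n_p}
$$
is a unit vector of~$\RR^{n_p}$. Let $n:=n_1+\dots+n_D$. For $g=(g_1,\dots,g_D)\in\RR^n$, with $g_p\in\RR^{n_p}$, and $\av\in[0,\infty)^D$, define
$$
H^{\av}_g(\sigma):=\sqrt N\sum_{p=1}^Da_p\langle g_p,\theta_p(\sigma)\rangle,
$$
and, for $\beta\in(0,\infty)$,
$$
F^\beta_N(\av,g):=\frac1{\beta N}\log\int\E^{\beta H^{\av}_g}\D\lambda,
\qquad
F^\infty_N(\av,g):=\frac1N\max_{\Sigma_N}H^{\av}_g.
$$
These quantities are non-negative, non-decreasing in~$\beta$, and convex in each of~$\av$ and~$g$. We write~$G$ for a standard Gaussian vector of~$\RR^n$ and~$\gamma$ for its law.

\begin{assumption}\label{ass:main}
The inverse temperature $\beta\in(0,\infty]$ is fixed, and $F_N:=F_N^\beta(\av^N,G)$, where $\av^N\in[0,\infty)^D$ converges to a vector~$\av$ with $a_1=0$.
\end{assumption}

The condition $a_1=0$ means that there is no external field. The model~\eqref{eq:pspin} is obtained on the cube when~$\av^N$ is the $p$-th basis vector. We let the coefficients depend on~$N$ in order to cover sums with repeated indices (Corollary~\ref{cor:tensor}). From the theory of the Parisi formula we only need the existence of the limit, in the following form, which is derived in Appendix~\ref{sec:conventions}.

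\begin{lemma}\label{lem:limit}
Under Assumption~\ref{ass:main}, $F_N$ converges in~$L^1$ to a constant~$\Pp_\beta(\av)$, which does not depend on the sequence~$(\av^N)$. The function~$\Pp_\beta$ is Lipschitz, convex, non-decreasing in each coordinate and vanishes only at the origin. Moreover $\Pp_\infty=\sup_{\beta<\infty}\Pp_\beta$.
\end{lemma}

\subsection{Main large deviations results}

\begin{definition}\label{def:rate}
For $2\leq p\leq D$ and $u\in[0,1]$, set
$$
\Pp^{(p)}(u):=\Pp_\beta(0,\dots,0,ua_p,a_{p+1},\dots,a_D),
\qquad
\Ii(u):=\frac{u^2-1}{2}-\log(u)\in[0,\infty].
$$
For~$x$ in the open interval $\Delta_p:=(\Pp^{(p)}(0),\Pp^{(p)}(1))$, let $u_p(x)\in(0,1)$ be the solution of $\Pp^{(p)}(u)=x$, and
$$
\Jj_p(x):=\frac{\Ii(u_p(x))}{p!}.
$$
\end{definition}

The solution is unique, because a convex non-decreasing function is strictly increasing once it has left its minimum. Since $\Pp^{(p)}(0)=\Pp^{(p+1)}(1)$, the intervals $\Delta_D,\dots,\Delta_2$, some of which may be empty, cover $(0,\Pp_\beta(\av))$ up to finitely many points.

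\begin{theorem}\label{thm:LDP}
Let Assumption~\ref{ass:main} hold.
\begin{enumerate}[(i)]
\item For $p\geq3$ and $x\in\Delta_p$,
$$
\lim_{N\uparrow\infty}\frac1{N^p}\log\PP(F_N\leq x)=-\Jj_p(x).
$$
\item For $x\in\Delta_2$,
$$
-\Jj_2(x)\leq\liminf_{N\uparrow\infty}\frac1{N^2}\log\PP(F_N\leq x)\leq\limsup_{N\uparrow\infty}\frac1{N^2}\log\PP(F_N\leq x)<0.
$$
\end{enumerate}
\end{theorem}

The argument also describes the disorder that produces the deviation.

\begin{proposition}\label{prop:conditioned}
In case~(i), a vector~$\widetilde G$ with the law of~$G$ given $\{F_N\leq x\}$ can be coupled with~$G$ so that $\EE[|\widetilde G_p-u_p(x)G_p|^2]=o(N^p)$.
\end{proposition}

Both statements are proved in Appendix~\ref{sec:mainproof}.

\subsection{Properties of the rate function}

\begin{lemma}\label{lem:rate}
If~$\Delta_p$ is not empty, then~$\Jj_p$ is positive, decreasing and convex on~$\Delta_p$. With~$d_p$ the left derivative of~$\Pp^{(p)}$ at~$1$,
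$$
\Jj_p\left(\Pp^{(p)}(1)-\eps\right)\sim\frac{\eps^2}{p!\,d_p^2},\qquad\text{as }\eps\downarrow0.
$$
\end{lemma}

\begin{proof}
The function~$u_p$ is increasing and concave, with slope $1/d_p\in(0,\infty)$ at the right end of~$\Delta_p$. The function~$\Ii$ is decreasing and convex on $(0,1]$, and $\Ii(u)\sim(1-u)^2$ as $u\uparrow1$.
\end{proof}

\subsection{Consistency with known cases}

\begin{remark}\
\begin{enumerate}[(i)]
\item For~\eqref{eq:pspin} with $p\geq3$ and~$\beta$ small, $\Pp^{(p)}(u)=\beta u^2/2$, so that $d_p=\beta$. Lemma~\ref{lem:rate} then matches the tail of a Gaussian law with variance $p!\beta^2/(2N^p)$, which is the one in the central limit theorem for~$F_N$ at high temperature~\cite{BKL,BS}.
\item The formula in Theorem~\ref{thm:LDP}(i) should not be expected for $p=2$. The lower tail rate of the largest eigenvalue of a Gaussian matrix vanishes like~$\eps^3$~\cite{DM}, and the prediction of~\cite{PR10} for the SK model at low temperature is~$\eps^{12/5}$. It is cheaper to push the edge of the spectrum than to shrink the whole matrix. The theorem says that no such saving exists in higher degree.
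\end{enumerate}
\end{remark}

\section{Pure models and random tensors}\label{sec:applications}

In this section~$\av$ is the $p$-th basis vector, and we write $\Pp:=\Pp_\beta(\av)$ and $\ef_p:=\Pp_\infty(\av)$. Then $\Delta_p=(0,\Pp)$ and~$u_p$ maps it onto $(0,1)$. For $\beta=\infty$ we have $u_p(x)=x/\ef_p$, which gives~\eqref{eq:intro}.

\subsection{Negative moments}
The partition function is $\E^{\beta NF_N}$, so the next statement describes its negative moments of order~$N^{p-1}$.

\begin{corollary}
For $p\geq3$ and $k>0$,
$$
\lim_{N\uparrow\infty}\frac1{N^p}\log\EE\left[\E^{-kN^pF_N}\right]=-\min_{u\in(0,1]}\left\{k\Pp^{(p)}(u)+\frac{\Ii(u)}{p!}\right\}.
$$
\end{corollary}

\begin{proof}
The expectation is at least $\E^{-kN^px}\PP(F_N\leq x)$ for every $x\in(0,\Pp)$. Since $F_N\geq0$, it is at most $\E^{-kN^px_{m-1}}+\sum_{j=1}^{m-1}\E^{-kN^px_{j-1}}\PP(F_N\leq x_j)$, where $x_j:=j\Pp/m$. Apply Theorem~\ref{thm:LDP}(i) and let $m\uparrow\infty$.
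\end{proof}

\subsection{Sums with repeated indices}
Many authors, especially on the sphere, work with the centred Gaussian process~$\widehat H_N$ of covariance $N(\sigma\cdot\tau)^p$, which is a sum over all $p$-tuples of indices. Let~$\widehat F_N$ be its free energy, or its ground state energy if $\beta=\infty$. By~\eqref{eq:conventions} and Lemma~\ref{lem:harmonics}(ii),
\begin{equation}\label{eq:Fhat}
\widehat F_N=F_N+\zeta_N\quad\text{in law},
\end{equation}
where~$F_N$ satisfies Assumption~\ref{ass:main} and~$\zeta_N$, the spatial mean of $\widehat H_N/N$, is an independent centred Gaussian variable. It vanishes for odd~$p$, and its variance is equivalent to $(p-1)!!N^{-1-p/2}$ for even~$p$.

\begin{corollary}\label{cor:tensor}
On the cube and on the sphere, for every $\beta\in(0,\infty]$:
\begin{enumerate}[(i)]
\item if $p\geq3$ is odd and $0<x<\Pp$, then $N^{-p}\log\PP(\widehat F_N\leq x)$ converges to $-\Jj_p(x)$;
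\item if $p\geq4$ is even and $x<\Pp$, then
$$
\lim_{N\uparrow\infty}\frac{1}{N^{1+p/2}}\log\PP(\widehat F_N\leq x)=-\frac{(\Pp-x)^2}{2(p-1)!!};
$$
\item if $p=2$ and $x<\Pp$, there are $c,C>0$ with $\E^{-CN^2}\leq\PP(\widehat F_N\leq x)\leq\E^{-cN^2}$ for large~$N$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part~(i) is Theorem~\ref{thm:LDP}(i). For even~$p$ and small $\eps>0$, \eqref{eq:Fhat} gives
\begin{align*}
\PP(\widehat F_N\leq x)&\geq\PP(F_N\leq\Pp+\eps)\,\PP(\zeta_N\leq x-\Pp-\eps),\\
\PP(\widehat F_N\leq x)&\leq\PP(F_N\leq\Pp-\eps)+\PP(\zeta_N\leq x-\Pp+\eps).
\end{align*}
Here $\PP(F_N\leq\Pp+\eps)$ tends to one, and $\PP(F_N\leq\Pp-\eps)\leq\E^{-c(\eps)N^p}$ by Theorem~\ref{thm:LDP}. The Gaussian tail of~$\zeta_N$ yields~(iii). Since $p>1+p/2$ for $p\geq4$, it also yields~(ii) as $\eps\downarrow0$.
\end{proof}

\subsection{The injective norm}
Equip the space of symmetric tensors in $(\RR^N)^{\otimes p}$, of dimension $d=\binom{N+p-1}{p}$, with the induced Euclidean norm~$|\cdot|$ and volume. Let~$\Gamma$ be a standard Gaussian vector in this space, and~$B$ the unit ball of
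$$
\|A\|_{\inj}:=\max_{|\sigma|=1}\left|\langle A,\sigma^{\otimes p}\rangle\right|.
$$
The order of magnitude of $\vol(B)^{1/d}$ is classical, see for instance~\cite{DP}. We obtain the constant, in terms of the spherical ground state energy~$\ef_p$.

\begin{corollary}\label{cor:volume}
For $p\geq3$ and $u\in(0,1)$,
$$
\lim_{N\uparrow\infty}\frac1d\log\PP\left(\|\Gamma\|_{\inj}\leq u\,\ef_p\sqrt N\right)=-\Ii(u),
\qquad
\lim_{N\uparrow\infty}\sqrt N\vol(B)^{\frac1d}=\frac{\sqrt{2\pi\E}}{\ef_p}.
$$
\end{corollary}

\begin{proof}
The process $\sqrt N\langle\Gamma,\sigma^{\otimes p}\rangle$ has the law of~$\widehat H_N$. Hence $\|\Gamma\|_{\inj}/\sqrt N$ has the law of $\max_{\Sigma_N}|N^{-1}H_G^{\av^N}+\zeta_N|$, and it converges in probability to~$\ef_p$. The function
$$
z\mapsto\PP\left(\max_{\Sigma_N}\left|N^{-1}H_G^{\av^N}+z\right|\leq u\,\ef_p\right)
$$
is even, and log-concave by Pr\'ekopa's theorem, so it is maximal at $z=0$. There it is at most $\PP(F^\infty_N(\av^N,G)\leq u\,\ef_p)$, and Theorem~\ref{thm:LDP}(i) gives the upper bound in the first limit. The lower bound follows from the entropy inequality~\eqref{eq:entropy}, applied to the law of~$v\Gamma$ with $v<u$, on letting $v\uparrow u$.

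By polarisation, each of the~$N^{p-1}$ vectors $(A_{i_1\dots i_{p-1}j})_{j\leq N}$ has norm at most $C\|A\|_{\inj}$, where~$C$ depends only on~$p$. With $r:=u\,\ef_p\sqrt N$ we thus have $|A|^2\leq C'u^2d$ on~$rB$, so that
$$
\E^{-C'u^2d}\leq\frac{\PP(\Gamma\in rB)}{(2\pi)^{-d/2}r^d\vol(B)}\leq1.
$$
Take $d$-th roots, use $\E^{-\Ii(u)}=u\E^{(1-u^2)/2}$, and let $N\uparrow\infty$ and then $u\downarrow0$.
\end{proof}

\section{Conclusion}

Without external field, a lower deviation driven by an interaction of degree $p\geq3$ costs, to leading order, the relative entropy of a uniform contraction of its couplings. The rate function is therefore explicit in terms of the Parisi value, whatever the type of replica symmetry breaking. For degree two we have found the speed~$N^2$ only. The existence of the limit at that speed, and the exponent $12/5$ of~\cite{PR10}, are not settled here.

\appendix

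\section{Comparison of the two conventions}\label{sec:conventions}

In both appendices, $C$ denotes a constant that does not depend on~$N$ and may change from line to line. By the addition formula, $\langle\theta_p(\sigma),\theta_p(\tau)\rangle=Q_p(\sigma\cdot\tau)$, where~$Q_p$ is the Krawtchouk or Gegenbauer polynomial normalised by $Q_p(1)=1$. One has $Q_0=1$, $Q_1(r)=r$ and
\begin{equation}\label{eq:recursion}
rQ_p(r)=(1-\delta_p)Q_{p+1}(r)+\delta_pQ_{p-1}(r),
\end{equation}
with $\delta_p=p/N$ on the cube and $\delta_p=p/(N+2p-2)$ on the sphere.

\begin{lemma}\label{lem:harmonics}
For $1\leq p\leq D$ and~$N$ large:
\begin{enumerate}[(i)]
\item $|Q_p(r)|\leq C(r^2+N^{-1})^{p/2}$ on $[-1,1]$;
\item $r^p=\sum_{j=0}^pc_{p,j}Q_j(r)$, where the $c_{p,j}$ are non-negative, sum to one and vanish for odd $p-j$; moreover $c_{p,p}\to1$, and $c_{p,0}\sim(p-1)!!N^{-p/2}$ for even~$p$;
\item $\theta_p(\sigma)=\Pi_p\sigma^{\otimes p}$ on~$\Sigma_N$, for a linear map~$\Pi_p$ of norm at most~$2$.
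\end{enumerate}
\end{lemma}

\begin{proof}
Parts~(i) and~(ii) follow from~\eqref{eq:recursion} by induction, apart from the last claim. For this, note that $c_{p,0}=\iint(\sigma\cdot\tau)^p\D\lambda\D\lambda$ and that the moments of $\sqrt N\sigma\cdot\tau$ under $\lambda\otimes\lambda$ converge to the Gaussian ones. By~(ii), any finitely supported signed measure~$\alpha$ on~$\Sigma_N$ satisfies
$$
\left|\int\sigma^{\otimes p}\D\alpha\right|^2=\sum_jc_{p,j}\left|\int\theta_j\D\alpha\right|^2\geq c_{p,p}\left|\int\theta_p\D\alpha\right|^2,
$$
which gives~(iii).
\end{proof}

It follows from~(ii) that the centred Gaussian process with covariance $N\sum_pa_p^2(\sigma\cdot\tau)^p$ has the law of
\begin{equation}\label{eq:conventions}
H_G^{\av^N}+N\zeta_N,\qquad\text{where}\quad(a^N_j)^2=\sum_{p\geq j}a_p^2c_{p,j}\longrightarrow a_j^2,
\end{equation}
and~$\zeta_N$ is an independent centred Gaussian variable with variance $N^{-1}\sum_pa_p^2c_{p,0}$.

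\begin{proof}[Proof of Lemma~\ref{lem:limit}]
For the process~\eqref{eq:conventions}, the expected free energy converges for every finite~$\beta$, by~\cite{Tal06,Panchenko} on the cube and~\cite{Tal06s,ChenSphere} on the sphere. The limit equals $\beta|\av|^2/2$ for small~$\beta$, and the expected ground state energy converges to its supremum over~$\beta$~\cite{AC,CS,JT}.

By Lemma~\ref{lem:harmonics}(iii), $|\theta_p(\sigma)-\theta_p(\tau)|\leq2p|\sigma-\tau|$, and the Sudakov-Fernique inequality gives $\EE[\max_{\Sigma_N}|\langle G_p,\theta_p\rangle|]\leq C\sqrt N$. Hence $\av\mapsto\EE[F_N^\beta(\av,G)]$ is Lipschitz, uniformly in~$N$ and~$\beta$, and the limit is the same for all sequences converging to~$\av$. Viewed on~$\RR^D$, this function is convex and even in each coordinate, so it is non-decreasing in each coordinate on $[0,\infty)^D$. Finally $F_N^\beta(\av^N,\cdot)$ is Lipschitz with constant $|\av^N|/\sqrt N$, so the variance of~$F_N$ tends to zero.
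\end{proof}

We shall also use the symmetries of the model. The signed permutations act transitively on the cube, and the orthogonal group on the sphere. In both cases $\theta_p(O\sigma)=\varrho_p(O)\theta_p(\sigma)$ for an irreducible orthogonal representation~$\varrho_p$. With $\varrho:=\varrho_1\oplus\dots\oplus\varrho_D$,
\begin{equation}\label{eq:symmetry}
H^{\av}_{\varrho(O)g}(O\sigma)=H^{\av}_g(\sigma).
\end{equation}
The dimensions $n_1,\dots,n_D$ are distinct. By Schur's lemma, a symmetric matrix that commutes with~$\varrho$ is block diagonal, and is a multiple of the identity on each~$\RR^{n_p}$.

\section{Proofs of the main results}\label{sec:proofs}

For matrices, $\langle A,B\rangle:=\tr(A^\top B)$, and $\|\cdot\|_1$, $\|\cdot\|_2$, $\|\cdot\|_{\op}$ are the trace, Frobenius and operator norms. For $\rho\in[0,1]$, let $G^\rho:=\rho G+\sqrt{1-\rho^2}G'$, with~$G'$ an independent copy of~$G$, and $\OU_\rho f(G):=\EE[f(G^\rho)|G]$. The operator~$\OU_\rho$ multiplies the Hermite component of degree~$l$ by~$\rho^l$. All the limits in~$N$ below may be taken along a subsequence.

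\subsection{Overlap estimates}
In this subsection and the next, we fix $\bv\in[0,\infty)^D$ with $b_1=0$, and constants may depend on~$\bv$. Let~$\mu_g$ be the probability measure proportional to $\exp(H_g^{\bv})\lambda$, and
$$
m_q(g):=\int\theta_q\D\mu_g,\qquad
\Xi_{qp}(g):=\half\iint\left(\theta_q(\sigma)-\theta_q(\sigma')\right)\left(\theta_p(\sigma)-\theta_p(\sigma')\right)^\top\mu_g(\D\sigma)\mu_g(\D\sigma').
$$
Thus~$\Xi_{qp}$ is the covariance matrix of the unit vectors~$\theta_q$ and~$\theta_p$. Writing~$\nabla_p$ for the Jacobian in~$g_p$, we have
\begin{equation}\label{eq:gradm}
\nabla_pm_q=\sqrt Nb_p\Xi_{qp}\qquad\text{and}\qquad\|\Xi_{qp}\|_1\leq1.
\end{equation}
By~\eqref{eq:symmetry}, $\EE[\mu_G]=\lambda$, and hence $\EE[m_q(G)]=0$.

Given $(G,G^\rho)$, draw independently $\sigma^1,\sigma^2,\dots$ from~$\mu_G$ and $\tau^1,\tau^2,\dots$ from~$\mu_{G^\rho}$, and let~$\EE_\rho$ be the expectation over all these variables. The overlaps $R_{ij}:=\sigma^i\cdot\tau^j$ all have the law of $R:=R_{11}$. Set $V_{ij}:=1+NR_{ij}^2$, $V:=V_{11}$ and $\xi:=\sum_pb_p^2Q_p$. By Lemma~\ref{lem:harmonics}(i), there is $L\geq1$ such that
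\begin{equation}\label{eq:xi}
N|\xi(R)|\leq LV,\qquad\text{and}\qquad N|\xi(R)|\leq LN^{-\half}V^{\frac32}\quad\text{if }b_2=0.
\end{equation}
For smooth~$\Phi$ with bounded derivatives, the derivative in~$\rho$ of $\EE[\Phi(G,G^\rho)]$ is $\sum_l\EE[\partial_{g_l}\partial_{g'_l}\Phi(G,G^\rho)]$, the sum being over all~$n$ coordinates. For a bounded function~$f$ of $(\sigma^i,\tau^i)_{i\leq k}$, this gives
\begin{equation}\label{eq:derivative}
\frac{\D}{\D\rho}\EE_\rho[f]=\sum_{i,j=1}^{k+1}\epsilon_i\epsilon_j\,\EE_\rho\left[fN\xi(R_{ij})\right],
\qquad\epsilon_1=\dots=\epsilon_k=1,\quad\epsilon_{k+1}=-k.
\end{equation}

\begin{lemma}\label{lem:chaos}
Let $\rho_0:=1/(32L)$.
\begin{enumerate}[(i)]
\item For $\rho\leq\rho_0$, $\EE_\rho[\E^{V/8}]\leq2$.
\item For every $\rho<1$ there are $c,M>0$, independent of~$N$, such that for all $\eta\in(0,1)$ and $\kappa:=c\eta^M$,
$$
\EE_\rho\left[\E^{\kappa NR}\right]\leq\E^{\kappa\eta N}+\E.
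$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\phi(\rho,t):=\EE_\rho[\E^{tV}]$ for $t\geq0$. H\"older's inequality gives $\EE_\rho[V^lV_{ij}]\leq\EE_\rho[V^{l+1}]$ for every~$l$, so that $\EE_\rho[\E^{tV}V_{ij}]\leq\partial_t\phi$. By~\eqref{eq:xi} and~\eqref{eq:derivative} with $k=1$, $\partial_\rho\phi\leq4L\partial_t\phi$. Hence $\phi(\rho,\frac14-4L\rho)$ is non-increasing on $[0,\rho_0]$, where $\frac14-4L\rho\geq\frac18$. At $\rho=0$ the points $\sigma^1,\tau^1$ are independent and uniform, and the even moments of $\sqrt NR$ are at most the standard Gaussian ones. Therefore $\phi(0,\frac14)\leq\E^{1/4}\sqrt2\leq2$.

(ii) Let $m\geq1$ be an integer. By~(i), $\EE_\rho[R^{2m}]\leq2\,m!(8/N)^m\leq(16m/N)^m$ for $\rho\leq\rho_0$. With $\Theta(g):=\int\sigma^{\otimes2m}\mu_g(\D\sigma)$, we have for every~$\rho$
$$
\EE_\rho[R^{2m}]=\EE\left[\langle\Theta(G),\OU_\rho\Theta(G)\rangle\right]=\sum_{l\geq0}w_l\rho^l,\qquad\text{where } w_l\geq0,\quad\sum_lw_l\leq1.
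$$
Choose $\alpha\in(0,1]$ with $\rho\leq\rho_0^\alpha$. By H\"older's inequality,
$$
\EE_\rho[R^{2m}]\leq\left(\sum_lw_l\rho_0^l\right)^\alpha\leq\left(\frac{16m}N\right)^{\alpha m}.
$$
Take $\kappa:=\frac1{16}(\eta^2/\E)^{1/\alpha}$ and $m:=\lfloor\kappa N\rfloor$. By Markov's inequality, the event $\{|R|>\eta\}$ has probability at most $\E^{-m}\leq\E^{1-\kappa N}$; this is also true if $m=0$. Since $R\leq1$, the claim follows.
\end{proof}

\subsection{Estimates on the Gibbs covariance}
Lemma~\ref{lem:chaos}(ii) only controls overlaps of order one, while we need information at the scale~$N^{-1/2}$. The next lemma reaches this scale by moving each configuration slightly. It writes a random vector approximately as a conditional expectation of a Gaussian one; compare~\cite{vH}, where this is done exactly for subgaussian vectors.

\begin{lemma}\label{lem:move}
Let~$\pi$ be a probability measure on the unit sphere of~$\RR^N$, let $s>0$ and $\omega:=s^{-1}\log\iint\E^{s\,\sigma\cdot\tau}\pi(\D\sigma)\pi(\D\tau)$. There is a Borel map~$y$ from the sphere to the closed unit ball such that, for all $|v|\leq1$ and all integers $m\geq1$,
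$$
\int|\sigma-y(\sigma)|^2\pi(\D\sigma)\leq2\omega
\qquad\text{and}\qquad
\int(v\cdot y(\sigma))^{2m}\pi(\D\sigma)\leq\frac{(2m-1)!!}{s^m}.
$$
\end{lemma}

\begin{proof}
Let~$X$ have law~$\pi$, let~$Z$ be an independent standard Gaussian vector of~$\RR^N$, and $W:=\sqrt sX+Z$. The density of~$W$ with respect to the law of~$Z$ is $\ell(w)=\int\E^{\sqrt s\,\sigma\cdot w-s/2}\pi(\D\sigma)$. By Jensen's inequality, the relative entropy satisfies
$$
\EE[\log\ell(W)]\leq\log\EE[\ell(Z)^2]=s\omega.
$$
Talagrand's inequality~\cite{Tal96} bounds the squared quadratic Wasserstein distance to the standard Gaussian law by twice the relative entropy. On an extension of the probability space there is thus a standard Gaussian vector~$Z'$ with $\EE[|W-Z'|^2]\leq2s\omega$. Put $y_0(X):=s^{-1/2}\EE[Z'|X]$. Since $X=s^{-1/2}\EE[W|X]$, both bounds hold for~$y_0$ by the conditional Jensen inequality. They remain true for its projection $y:=y_0/\max(1,|y_0|)$ onto the unit ball.
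\end{proof}

\begin{lemma}\label{lem:split}
Let $\rho<1$ and $1\leq p,q\leq D$. There are $C,M>0$ such that, for each $\eps\in(0,1)$ and all~$N$ large enough in terms of~$\eps$, one can write $\OU_\rho\Xi_{qp}=A+B$, where the matrices~$A$ and~$B$ are functions of~$G$ and
$$
\|A\|_2\leq C\eps^{-M}N^{-\frac{p+q}4},\qquad\EE[\|B\|_1]\leq C\eps.
$$
\end{lemma}

\begin{proof}
Let~$\kappa$ be given by Lemma~\ref{lem:chaos}(ii) for the correlation~$\rho^2$ and $\eta:=\eps^2$. For each value of~$G$, apply Lemma~\ref{lem:move} with $s:=\kappa N$ and $\pi:=\EE[\mu_{G^\rho}|G]$, and call~$\omega(G)$ and~$y$ the outcome. Two copies of~$G^\rho$ that are conditionally independent given~$G$ have correlation~$\rho^2$. Hence, by Jensen's inequality and for~$N$ large,
\begin{equation}\label{eq:omega}
\EE[\omega(G)]\leq\frac1{\kappa N}\log\EE_{\rho^2}\left[\E^{\kappa NR}\right]\leq2\eps^2.
\end{equation}

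Now fix~$G$, and write~$\EE^G$ for the conditional expectation. By Lemma~\ref{lem:harmonics}(iii), $\OU_\rho\Xi_{qp}$ is a combination, with coefficients~$\pm\half$, of four matrices of the form
$$
\Pi_q\,\EE^G\left[X_1^{\otimes q}(X_2^{\otimes p})^\top\right]\Pi_p^\top,
$$
where~$X_1$ and~$X_2$ both have law~$\pi$ but need not be independent. Replace~$X_i$ by $Y_i:=y(X_i)$. The map $v\mapsto v^{\otimes p}$ is $p$-Lipschitz on the unit ball, and $\|vw^\top\|_1=|v||w|$. Each matrix therefore changes by at most $C\sqrt{\omega(G)}$ in trace norm. If $(Y_1',Y_2')$ is an independent copy of $(Y_1,Y_2)$, then
$$
\left\|\EE^G\left[Y_1^{\otimes q}(Y_2^{\otimes p})^\top\right]\right\|_2^2=\EE^G\left[(Y_1\cdot Y_1')^q(Y_2\cdot Y_2')^p\right]\leq C(\kappa N)^{-\frac{p+q}2},
$$
by the Cauchy-Schwarz inequality and Lemma~\ref{lem:move} with $v=Y_i'$. So $\OU_\rho\Xi_{qp}$ lies within $C\sqrt{\omega(G)}$, in trace norm, of the Frobenius ball of radius $C(\kappa N)^{-(p+q)/4}$. Let~$A$ be a measurable choice of a nearest point of this ball. The lemma follows from~\eqref{eq:omega}, since~$\kappa$ is a constant times a power of~$\eps$.
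\end{proof}

The next proposition is the central estimate. Its second case is the only place where degree two differs from the higher degrees.

\begin{proposition}\label{prop:isotropy}
Let $J=J_N(G)$ be $n_q\times n_p$ matrices with $\|J\|_{\op}\leq1$. Assume that either
\begin{enumerate}[(a)]
\item $\EE[\|J\|_2^2]=o(N^{(p+q)/2})$, or
\item $b_2=0$, $p=q$ and $\EE[J]=0$.
\end{enumerate}
Then $h_N(\rho):=\EE[\langle J,\OU_\rho\Xi_{qp}\rangle]$ tends to zero for every $\rho\in(0,1)$.
\end{proposition}

Condition~(a) always holds when $p\neq q$, because $\|J\|_2^2\leq\min(n_p,n_q)$.

\begin{proof}
In case~(a), Lemma~\ref{lem:split} gives $|h_N(\rho)|\leq C\eps^{-M}N^{-(p+q)/4}\EE[\|J\|_2]+C\eps$, and we let $N\uparrow\infty$ and then $\eps\downarrow0$. We treat case~(b) in two steps, writing $\Xi:=\Xi_{pp}$.

\emph{Small correlations.} Let $\psi(\rho):=n_p\EE[\langle\Xi(G),\Xi(G^\rho)\rangle]$. Then $\psi(\rho)=\EE_\rho[f]$, where
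$$
f:=\frac{n_p}4\big(Q_p(R_{11})-Q_p(R_{12})-Q_p(R_{21})+Q_p(R_{22})\big)^2\leq C\max_{i,j\leq2}V_{ij}^p
$$
by Lemma~\ref{lem:harmonics}(i). Formula~\eqref{eq:derivative} with $k=2$, the second bound in~\eqref{eq:xi} and Lemma~\ref{lem:chaos}(i) show that $|\psi'|\leq CN^{-1/2}$ on $[0,\rho_0]$. Since $\EE[J]=0$ and $\|J\|_2^2\leq n_p$, we obtain, for $\rho\leq\rho_0$,
\begin{equation}\label{eq:smallrho}
h_N(\rho)^2\leq n_p\EE\left[\|\OU_\rho\Xi-\EE[\Xi]\|_2^2\right]=\psi(\rho^2)-\psi(0)\leq CN^{-\half}.
\end{equation}

\emph{Analytic continuation.} Fix $\rho_1\in(0,1)$. For $k\geq1$, let $\OU_{\rho_1}\Xi=A_k+B_k$ be the decomposition of Lemma~\ref{lem:split} with $\eps=2^{-k}$. With a superscript~$(l)$ for the Hermite component of degree~$l$, set
$$
\chi_{k,N}(z):=\sum_{l\geq0}\E^{-lz}\,\EE\left[\langle J^{(l)},A_k^{(l)}\rangle\right],\qquad\Re(z)>0.
$$
This function is holomorphic, and bounded by $\sqrt{n_p}\,\EE[\|A_k\|_2^2]^{1/2}\leq C2^{Mk}$. For real $z>0$ it equals $\EE[\langle J,\OU_{\E^{-z}}A_k\rangle]$, so that
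\begin{equation}\label{eq:realaxis}
\left|h_N(\rho_1\E^{-z})-\chi_{k,N}(z)\right|\leq\EE[\|B_k\|_1]\leq C2^{-k}.
\end{equation}
The constants do not depend on~$k$. By Montel's theorem and a diagonal argument, any subsequence has a further subsequence along which, for every~$k$, $\chi_{k,N}$ converges locally uniformly to a holomorphic function~$\chi_k$. Then $|\chi_{k+1}-\chi_k|$ is at most~$C2^{Mk}$ on the half-plane, and at most~$C2^{-k}$ on the positive axis by~\eqref{eq:realaxis}. The three lines theorem in the variable~$\log(z)$ yields
$$
|\chi_{k+1}(z)-\chi_k(z)|\leq C2^{-k(1-\vartheta)+Mk\vartheta},\qquad\text{where }\vartheta:=\frac4\pi|\arg(z)|\leq1.
$$
Hence~$\chi_k$ converges locally uniformly on the sector $\{\vartheta<1/(M+1)\}$ to a holomorphic function~$\chi$. By~\eqref{eq:realaxis}, $h_N(\rho_1\E^{-z})$ converges to~$\chi(z)$ along the subsequence, for every $z>0$. By~\eqref{eq:smallrho}, $\chi$ vanishes for large real~$z$, and therefore everywhere. The initial subsequence and~$\rho_1$ were arbitrary, so the proposition follows.
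\end{proof}

\begin{corollary}\label{cor:linear}
Let $\Psi=(\Psi_1,\dots,\Psi_D):\RR^n\to\RR^n$ be $1$-Lipschitz maps. Suppose that every block~$\nabla_p\Psi_q(G)$ with $b_p\neq0$ satisfies~(a) or~(b). Then $\EE[\langle\Psi_q(G),m_q(G)\rangle]=o(\sqrt N)$ for every~$q$.
\end{corollary}

\begin{proof}
Since~$m_q(G)$ is centred, the Gaussian covariance identity and~\eqref{eq:gradm} give
$$
\EE[\langle\Psi_q(G),m_q(G)\rangle]=\sqrt N\sum_pb_p\int_0^1\EE\left[\langle\nabla_p\Psi_q,\OU_\rho\Xi_{qp}\rangle\right]\D\rho.
$$
The integrands are bounded by one and tend to zero by Proposition~\ref{prop:isotropy}.
\end{proof}

\subsection{Transport and Jensen's inequality}
Fix $x>0$. The set
$$
K:=\left\{g\in\RR^n:F_N^\beta(\av^N,g)\leq x\right\}
$$
is closed and convex, contains a neighbourhood of the origin, and is invariant under~$\varrho$ by~\eqref{eq:symmetry}. We use three classical facts.
\begin{itemize}
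\item There is a gradient~$S$ of a convex function, unique up to null sets, such that~$S(G)$ has law $\gamma(\cdot|K)$~\cite{Brenier}.
\item Since $\gamma(\cdot|K)$ has a log-concave density with respect to~$\gamma$, the map~$S$ is $1$-Lipschitz~\cite{Caffarelli,FGP}. Thus~$\nabla S$ is symmetric and $0\leq\nabla S\leq\mathrm{Id}$ almost everywhere.
\item The Monge-Amp\`ere equation $\gamma(K)\E^{-|g|^2/2}=\E^{-|S(g)|^2/2}\det\nabla S(g)$ holds almost everywhere~\cite{McCann}.
\end{itemize}
By uniqueness, $S$ commutes with~$\varrho$, and so does the symmetric matrix $U:=\EE[\nabla S(G)]$. Hence~$U$ acts on~$\RR^{n_q}$ as a scalar $v^N_q\in[0,1]$. The non-linear part of~$S$ is
$$
\Psi(g):=S(g)-Ug,\qquad\text{for which}\qquad\|\nabla\Psi\|_{\op}\leq1,\quad\EE[\nabla\Psi(G)]=0.
$$
The following two statements bound the cost and the constraint in terms of the numbers~$v_q^N$.

\begin{lemma}\label{lem:cost}
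We have
$$
-\log\gamma(K)\geq\sum_{q=1}^Dn_q\Ii(v_q^N)+\half\EE\left[|\Psi(G)|^2\right].
$$
\end{lemma}

\begin{proof}
Taking logarithms and expectations in the Monge-Amp\`ere equation,
$$
-\log\gamma(K)=\half\EE\left[|S(G)|^2\right]-\frac n2-\EE[\log\det\nabla S(G)].
$$
Gaussian integration by parts gives $\EE[\langle\Psi(G),UG\rangle]=\langle\EE[\nabla\Psi(G)],U\rangle=0$, and hence $\EE[|S(G)|^2]=\sum_qn_q(v_q^N)^2+\EE[|\Psi(G)|^2]$. By concavity, $\EE[\log\det\nabla S(G)]\leq\log\det U=\sum_qn_q\log(v_q^N)$.
\end{proof}

\begin{proposition}\label{prop:constraint}
Suppose that $v_q^N\to v_q$ for every~$q$, along a subsequence. Then
\begin{equation}\label{eq:constraint}
x\geq\Pp_\beta(0,0,v_3a_3,\dots,v_Da_D).
\end{equation}
If $v_q=1$ for all $q\geq2$, then $x\geq\Pp_\beta(\av)$.
\end{proposition}

\begin{proof}
Let $\beta'\leq\beta$ be finite and positive. Let~$\av'$ be the vector in~\eqref{eq:constraint} for the first claim, and $\av':=\av$ for the second. We use the Gibbs measure with coefficients $\bv:=\beta'\av'$. In both cases $b_1=0$, and each~$b_q$ equals either~$0$ or $\beta'v_qa_q$. Since $S(G)\in K$, Jensen's inequality under~$\mu_G$ gives
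$$
\beta'Nx\geq\log\int\exp\left(\beta'H^{\av^N}_{S(G)}\right)\D\lambda
\geq\log\int\exp\left(H_G^{\bv}\right)\D\lambda+\int\left(\beta'H^{\av^N}_{S(G)}-H_G^{\bv}\right)\D\mu_G.
$$
We insert $S_q(G)=v_q^NG_q+\Psi_q(G)$ and take expectations. Integration by parts and~\eqref{eq:gradm} give $\EE[\langle G_q,m_q(G)\rangle]=\sqrt Nb_q\EE[\tr\Xi_{qq}]$, so that
\begin{align*}
\beta'x\geq\beta'\EE\left[F_N^{\beta'}(\av',G)\right]
&+\sum_q\left(\beta'v_q^Na_q^N-b_q\right)b_q\EE[\tr\Xi_{qq}]\\
&+\frac{\beta'}{\sqrt N}\sum_qa_q^N\EE[\langle\Psi_q(G),m_q(G)\rangle].
\end{align*}
The first sum tends to zero by the choice of~$\bv$. The last term tends to zero by Corollary~\ref{cor:linear}, once its hypothesis is checked for the diagonal blocks with $p\geq2$. For the first claim, $b_2=0$ and these blocks satisfy~(b). For the second claim they satisfy~(a), because $0\leq\nabla_pS_p\leq\mathrm{Id}$ implies
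$$
\EE\left[\|\nabla_p\Psi_p\|_2^2\right]=\EE\left[\|\nabla_pS_p\|_2^2\right]-n_p(v_p^N)^2\leq n_pv_p^N(1-v_p^N)=o(N^p).
$$
Therefore $x\geq\Pp_{\beta'}(\av')$. Take $\beta'=\beta$ if~$\beta$ is finite, and otherwise let $\beta'\uparrow\infty$ and use Lemma~\ref{lem:limit}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:LDP} and Proposition~\ref{prop:conditioned}}\label{sec:mainproof}
Let $p\geq2$ and $x\in\Delta_p$. Then $x>0$ and $\PP(F_N\leq x)=\gamma(K)$.

\emph{Lower bound.} Comparing the masses that~$\nu$ and~$\gamma$ give to~$K$ and its complement, the relative entropy of any probability measure~$\nu$ satisfies
\begin{equation}\label{eq:entropy}
\Ent(\nu|\gamma)\geq-\nu(K)\log\gamma(K)-\log(2).
\end{equation}
Fix $w\in(0,u_p(x))$, so that $\Pp^{(p)}(w)<x$. Set $w_q:=\eps$ for $q<p$, $w_p:=w$ and $w_q:=1$ for $q>p$, with $\eps>0$ small enough that $\Pp_\beta(w_1a_1,\dots,w_Da_D)<x$. Let~$\nu$ be the law of $(w_qG_q)_{q\leq D}$. Then $\nu(K)\to1$ by Lemma~\ref{lem:limit}, while
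$$
\Ent(\nu|\gamma)=\sum_qn_q\Ii(w_q)=\frac{N^p}{p!}\left(\Ii(w)+o(1)\right).
$$
By~\eqref{eq:entropy}, and letting $w\uparrow u_p(x)$,
\begin{equation}\label{eq:lower}
\liminf_{N\uparrow\infty}N^{-p}\log\gamma(K)\geq-\Jj_p(x).
\end{equation}

\emph{Upper bound for $p\geq3$.} Let $(v_q)_{q\leq D}$ be any limit point of $(v_q^N)_{q\leq D}$. All the terms in Lemma~\ref{lem:cost} are non-negative. Together with~\eqref{eq:lower}, this forces $v_q=1$ for $q>p$, and $\Ii(v_p)\leq\Ii(u_p(x))$, that is $v_p\geq u_p(x)$. On the other hand, \eqref{eq:constraint} and the monotonicity of~$\Pp_\beta$ now give $x\geq\Pp^{(p)}(v_p)$, that is $v_p\leq u_p(x)$. Hence $v_p^N\to u_p(x)$, and Lemma~\ref{lem:cost} yields
$$
-N^{-p}\log\gamma(K)\geq\Jj_p(x)+\frac{\EE[|\Psi(G)|^2]}{2N^p}+o(1).
$$
With~\eqref{eq:lower}, this proves Theorem~\ref{thm:LDP}(i). It also shows that $\EE[|\Psi(G)|^2]=o(N^p)$, and Proposition~\ref{prop:conditioned} follows with $\widetilde G:=S(G)$.

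\emph{Upper bound for $p=2$.} Suppose that $N^{-2}\log\gamma(K)\to0$ along a subsequence, which we refine so that~$v_1^N$ converges. By Lemma~\ref{lem:cost}, $v_q^N\to1$ for all $q\geq2$. Proposition~\ref{prop:constraint} then gives $x\geq\Pp_\beta(\av)=\Pp^{(2)}(1)$, which contradicts $x\in\Delta_2$. With~\eqref{eq:lower}, this proves Theorem~\ref{thm:LDP}(ii). \qed

\end{document}
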